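\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\par\noindent\emph{Proof:} }{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Yang--Mills fields, Dulac series and the discreteness of the energy spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed real-analytic Riemannian four-manifold, and for any compact structure group, the moduli space of Yang--Mills connections of bounded energy is shown to have finitely many path components. The critical values of the Yang--Mills functional therefore form a discrete set; in particular this holds on $S^4$ and on $\R^4$. Near a bubble tree the moduli space is described by equations in finitely many variables, built from Dulac series, and a finiteness theorem is proved for such equations.
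\end{abstract}

\section{Introduction.}

Anti-self-dual solutions of the Yang--Mills equations on $\R^4$ and on its quotients often turn out to be algebraic objects. The ADHM construction \cite{ADHM,Do} turns instantons on $\R^4$ into matrices subject to polynomial equations. Charbonneau and Hurtubise \cite{CH} give a description of the same kind for solutions of Nahm's equations on the circle, and so for $SU(2)$ calorons on $\R^3\times S^1$. One consequence of such a description is finiteness: a moduli space cut out by polynomials has finitely many components, however complicated its ends may be.

The second order equations $d_A^*F_A=0$ have further solutions, already for $SU(2)$ on $S^4$ \cite{SSU,SS}. For these no monads are known, and the energy $\int|F_A|^2$ is not fixed by the topology. The most basic finiteness question is then whether the possible energies form a discrete set. Waldron and Yin \cite{WY} describe this as a well-known open problem, on $S^4$ as on any other closed four-manifold.

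Near one smooth solution all solutions have the same energy, by the \L ojasiewicz--Simon inequality \cite{Si,FM}. The difficulty is that a sequence of solutions can bubble. Gap theorems isolate the absolute minimum under hypotheses on the metric \cite{BL,Fe2,GKS}. Yin \cite{Yin} and Waldron and Yin \cite{WY} exclude certain bubbling configurations, and the latter treat a low range of energies on the trivial $SU(2)$ bundle over $S^4$. A general proof was proposed in the preprint \cite{Fe3}; the problem is nevertheless listed as open in \cite{WY}, and we make no use of that preprint. Our approach rests on three ideas.

The first is to follow the plan of \cite{CH}, though not its algebra: pass from fields to ordinary differential equations on intervals with matching conditions, from these to finitely many parameters, and then return. Our intervals are the necks of a bubble tree. On a neck $[0,T]\times S^3$ the Yang--Mills equations are a flow near a saddle point, as in the theory of cylindrical ends \cite{MMR}, and the eigenvalues at this saddle are integers.

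The second comes from the study of limit cycles. The passage past such a saddle has an expansion $\sum P_m(T)e^{-mT}$, with polynomials $P_m$, called a Dulac series. There is no reason for it to converge. However, Ilyashenko \cite{Il} showed that in the plane the series determines the passage, by letting $T$ be complex and applying the Phragm\'en--Lindel\"of principle; see also \cite{Ec}.

The third is that a bubble tree has several necks, whose lengths can be of very different orders, and these orders should be treated one at a time, starting from the largest. As in Wilkie's work on the exponential \cite{Wi}, a valuation does the bookkeeping. The outcome is the following.

\begin{theorem}\label{main}
Let $X$ be a closed four-manifold with a real-analytic Riemannian metric, let $G$ be a compact Lie group, and let $E>0$. The space of gauge equivalence classes of Yang--Mills connections of energy at most $E$, on all principal $G$-bundles over $X$, has finitely many path components in the $C^\infty$ topology. The energy takes only finitely many values on this space.
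\end{theorem}

By the removal of singularities \cite{U2}, the actions of finite action Yang--Mills fields on $\R^4$ thus form a closed discrete set. The theorem also applies to all Einstein metrics. It gives an energy gap above the instantons for every analytic metric, with no assumption of positivity or genericity. We make no claim for metrics that are merely smooth, or for $\R^3\times S^1$.

The argument has three parts.
\begin{itemize}
\item In Section \ref{sec:dulac} we define algebras of functions built from Dulac series, and state a finiteness theorem for their zero sets. Its proof occupies Section \ref{sec:division}.
\item In Section \ref{sec:neck} we show that the passage through a Yang--Mills neck is a function of this kind.
\item In Section \ref{sec:glue} we describe the solutions near a bubble tree as such a zero set, and deduce Theorem \ref{main}.
\end{itemize}

The first part contains the main difficulty. Finiteness theorems in several variables are known for multisummable series \cite{DS} and for non-resonant saddles \cite{KRS}, where no polynomials in $T$ occur; see also \cite{Mo} for planar polycycles. In our case the equations can force relations such as $T_1=e^{T_2}$, and to make $T_1$ complex one must move all the other variables with it. What makes this manageable is an estimate of Gevrey type. As in \cite{DS}, it makes a function with zero expansion doubly exponentially small, so that $T_1$ only has to move in a strip. In a strip, the quantities of lower order hardly change.

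\section{Dulac algebras.}\label{sec:dulac}

Banach spaces are complexifications of real ones, and our holomorphic maps are real at real points. Put $\Sigma_\eps=\{T:|\arg T|<\eps,\ \Re T>1/\eps\}$. A \emph{Dulac germ} with values in a Banach space $B$ is a holomorphic map $\Phi\colon\Sigma_\kappa\to B$, for some $\kappa>0$, for which there are $B$-valued polynomials $P_m$ with
\begin{equation}\label{dulac}
\Big\|\Phi(T)-\sum_{1\le m<N}P_m(T)e^{-mT}\Big\|\le e^{-\kappa N\Re T}
\quad\text{for all integers }1\le N\le e^{\kappa\Re T}.
\end{equation}
A Dulac germ tends to zero, and by Cauchy's estimate its derivative is a Dulac germ.

Fix the following data on $\R^n$: an affine map $v$ to some $\R^a$, linear forms $T_1,\dots,T_k$, and a finite dimensional $\Q$-vector space $\Lambda$ of linear forms containing the $T_j$. Put
\[D_\eps=\{x\in\C^n:|v(x)|<\eps,\ T_j(x)\in\Sigma_\eps\text{ for all }j\}.\]
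The \emph{Dulac algebra} $\A$ of these data consists of germs, as $\eps\to0$, of holomorphic functions on $D_\eps$. It is generated over $\R$ by the coordinates, the functions $e^\ell$ with $\ell\in\Lambda$, and all functions
\begin{equation}\label{generator}
\Psi\bigl(v,\Phi_1(T_1),\dots,\Phi_k(T_k)\bigr),
\end{equation}
where the $\Phi_j$ are Dulac germs and $\Psi$ is holomorphic near the origin. It is stable under differentiation. Its \emph{complexity} is the pair $(k,\dim\Lambda)$, ordered lexicographically. The number of coordinates does not enter.

We fix a non-principal ultrafilter on the indices $i$. ``Almost all'' refers to it, and limits and inequalities for sequences are taken along it. A \emph{point} is a sequence $p=(p_i)$ in $\R^n$ with $v(p)\to0$ and $T_j(p)\to+\infty$. It is \emph{moving} if it is not constant for almost all $i$.

Given finitely many elements of $\A$ and a small $\eps$, every real sequence in $D_\eps$ is a point for some Dulac algebra of no greater complexity that contains these elements. Indeed, one translates $v$, and includes in $v$ those $T_j$ that stay bounded. We call this \emph{recentering}.

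\begin{theorem}[Finiteness]\label{finite}
Let $p$ be a point. Let $\mathcal F\subset\A$ be a family of functions, holomorphic on a common $D_\eps$, that vanish at $p$. Then almost all the $p_i$ lie on a connected real-analytic submanifold of $D_\eps\cap\R^n$ on which every member of $\mathcal F$ vanishes.
\end{theorem}

We deduce this from a statement better suited to induction. A \emph{regular variety} is a set $Z=\{c_1=\dots=c_r=0,\ J\neq0\}$, where $c_j\in\A$ and $J$ is an $r\times r$ minor of $dc$. Split the coordinates as $x=(z,u)$, with $J=\det\partial c/\partial u$. The derivations
\[\delta_jg=\det\frac{\partial(c,g)}{\partial(u,z_j)}\]
of $\A$ kill $c$, and restrict on $Z$ to $J\,\partial/\partial z_j$. Summing over a basis of $\Lambda$, put
\[\mu(x)=2+|x|+\sum e^{|\ell(x)|},\qquad \rho=\min(1,|J|)/\mu .\]

\begin{theorem}\label{ABC}
Let $p$ be a point on a regular variety $Z$.

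(A) If $p$ is moving, then $\dim Z\ge1$.

(B) Let $g\in\A$. Suppose that $|\delta^\alpha g(p)|\le\rho(p)^M$ for each $M$ and each product $\delta^\alpha$ of the $\delta_j$, the empty one included. Then $g$ vanishes on $Z$ near $p_i$, for almost all $i$.

(C) Suppose that $\dim Z=1$, that $h\in\A$ has $h(p)\to+\infty$, and that $\ell(p)=o(h(p))$ for all $\ell\in\Lambda$. For each $R>0$ there are holomorphic discs $\gamma_i\colon\{|\zeta|<R\}\to Z$ with $\gamma_i(0)=p_i$ and $h(\gamma_i(\zeta))=h(p_i)+\zeta$, on which each $g\in\A$ with $g(p)\ne0$ is \emph{asymptotically constant}: $g\circ\gamma_i/g(p_i)\to1$ uniformly.
\end{theorem}

The proof is given in Section \ref{sec:division}. We first draw some consequences, by arguments familiar from \cite{Kh}.

\begin{lemma}\label{geometry}
Assume (A) and (B) for all algebras of complexity at most that of $\A$. Let $Z$ be a regular variety and $\eps$ be small. Let $M$ be the set of real points of $Z\cap D_\eps$ that satisfy finitely many inequalities $g_j>0$, with $g_j\in\A$.

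1) $M$ has finitely many components.

2) Let $\dim Z=1$, and let $p$ be a point on $Z$ at which some element of $\A$ is unbounded. Then the $p_i$ tend to one end of a real arc of $Z$. Near that end, each quotient of elements of $\A$ that is defined at $p$ is constant or strictly monotone.

3) Let $\theta$ be a coordinate that is positive and has no critical point on $M$, and let $M_0$ be a component of $M$ on which $\inf\theta=0$. Then there is a regular curve, for an algebra of the same complexity in more coordinates, with a real arc that projects into $M_0$ and on which $\inf\theta=0$.
\end{lemma}

\begin{proof}
Include the inequalities defining $D_\eps$ among the $g_j>0$. Adding a coordinate $y$ and the equation $yJ\prod g_j=1$, we make $M$ a closed submanifold of a Euclidean space.

1) The squared distance to a generic point is a Morse function on $M$, with a minimum on each component. Its critical points, with their Lagrange multipliers, are nonsingular solutions of a square system. Infinitely many of them would contradict (A), after recentering.

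2) Suppose that $g$ has infinitely many zeros on a component where it is not identically zero. After recentering they give a moving point $q$. By (B) there is a least $j\geq1$ with $\delta^jg(q)\ne0$. Then $q$ is a nonsingular zero of $(c,\delta^{j-1}g)$, against (A). The claim follows by applying this to numerators of derivatives, and using 1).

3) Write the Lagrange equations for the critical points, on the level sets of $\theta$ in $M$, of the squared distance to a point $a$. There is one more unknown than there are equations. By Sard's theorem the system has maximal rank at all its solutions, for generic $a$. It has a solution over each nonempty level set of $\theta$ in $M_0$. Take a sequence of these with $\theta\to0$. One minor is nonzero at almost all of them, and by 1) almost all lie on one component of the resulting regular curve.
\end{proof}

In the situation of 2), l'H\^opital's rule can be used to compute limits at $p$.

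\medskip
\noindent\emph{Proof of Theorem \ref{finite}:}
Choose $c_1,\dots,c_r$ vanishing at $p$, with a minor $J(p)\neq0$ and with $r$ maximal. If $g(p)=0$, then $\delta_jg(p)=0$ by maximality. So (B) applies to every $g\in\mathcal F$. By Lemma \ref{geometry}, one component of the real part of $Z\cap D_{\eps'}$, for a small $\eps'$, contains almost all the $p_i$. Each $g\in\mathcal F$ vanishes on an open subset of this component, hence on all of it.\hfill$\Box$

\section{Division: the proof of Theorem \ref{ABC}.}\label{sec:division}

We argue by induction on the complexity. A \emph{germ along $p$} is a sequence of holomorphic germs at the points $p_i$, two sequences being identified if they agree for almost all $i$. We shall place $\A$ in a noetherian ring of such germs. Write $\pp$ for the prime ideal of germs vanishing at $p$.

\begin{lemma}\label{ring}
Let $\mathcal R\supset\A$ be a noetherian ring of germs along $p$, stable under differentiation, whose elements are each bounded at $p$ by a power of $\mu$. Suppose that for every prime $\PP$, the ideal $\PP \mathcal R_\PP$ is generated by elements whose differentials are independent modulo $\PP$. Then (B) holds at $p$. If fewer than $n$ generators occur for $\pp$, then $\dim Z\geq1$.
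\end{lemma}

\begin{proof}
The last claim holds because the $dc_j(p)$ lie in the span of the differentials of the generators.

For (B), let $\PP$ consist of the $f$ with $|f(p)|\le\rho(p)^M$ for all $M$. This is a prime ideal, and $J\notin\PP$. It contains the ideal $I$ generated by $c$ and all the $\delta^\alpha g$. Complete $c$ to a system of generators $(c,f_1,f_2,\dots)$ of $\PP \mathcal R_\PP$ with independent differentials. There are $\mathcal R_\PP$-linear combinations $\partial_j$ of the $\delta$'s that are dual to the $f_j$, and they preserve $I\mathcal R_\PP$. If an element of $I$ is congruent to $\sum_{|\alpha|=o}a_\alpha f^\alpha$ modulo $c$, applying $\partial^\alpha$ shows that $a_\alpha\in\PP\mathcal R_\PP$. Thus $I\subset(c)+\PP^o\mathcal R_\PP$ for every $o$. By Krull's theorem $g\in(c)\mathcal R_\PP$. A denominator outside $\PP$ does not vanish at $p$, and (B) follows.
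\end{proof}

The hypotheses will come from R\"uckert's classical argument \cite{GR}.

\begin{lemma}\label{ruckert}
Let $\TT_0\subset\dots\subset\TT_r$ be rings, where $\TT_0$ is a field and $\TT_m$ consists of functions of $\nu_1,\dots,\nu_m$ over $\TT_0$, stable under linear changes of these variables and under $\partial/\partial\nu_j$. Suppose that, after a linear change, each nonzero $F\in\TT_m$ is a unit times a monic polynomial in $\TT_{m-1}[\nu_m]$, and that $\TT_m=F\TT_m+\TT_{m-1}[\nu_m]$.

Then $\TT_r$ is noetherian. Each prime $\PP$ is generated, after localizing at $\PP$, by at most $r$ elements whose differentials in $\nu$ are independent modulo $\PP$. If there are $r$ of them, $\TT_r/\PP$ is finite over $\TT_0$.
\end{lemma}

\begin{proof}
For $F\ne0$ the ring $\TT_m/(F)$ is finite over $\TT_{m-1}$, so $\TT_m$ is noetherian by induction. Let $\PP\ne0$ and $\PP'=\PP\cap\TT_{m-1}$. After a linear change, $\TT_m/\PP$ is finite over $\TT_{m-1}/\PP'$ and generated by $\nu_m$. Let $f$ be the minimal polynomial of $\nu_m$, with its denominators cleared. Then $\PP'$ and $f$ generate $\PP$ after localization, and $\partial f/\partial\nu_m\notin\PP$. Now use induction on $m$.
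\end{proof}

We begin with a change of coordinates. Choose linear coordinates that include a basis of the real span of $\Lambda$ and of the linear parts of $v$. Replace each remaining coordinate that is unbounded at $p$ by its inverse. This gives a Dulac algebra with the same data, and the old one lies in its localization at the inverted coordinates. So it suffices to construct $\mathcal R$ for the new algebra, and then to localize it.

Suppose first that every $\ell\in\Lambda$ is bounded at $p$. Then $k=0$ and $p$ converges. We take the ring of convergent power series at the limit, to which Lemma \ref{ruckert} applies with $\TT_0=\R$. If $p$ is moving, $\pp$ is not maximal, and we get (A) and (B). For (C), almost all the $p_i$ lie on one branch of an analytic curve, at parameter values $\tau_i\to0$. Every $g$ is meromorphic in $\tau$, and $h$ has a pole. On the required discs $\tau/\tau_i\to1$, which proves (C).

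From now on, some $\ell\in\Lambda$ is unbounded at $p$.

\medskip\noindent\textbf{The variables of lower order.}
Choose $S\in\Lambda$ with $S(p)\to+\infty$ and $\ell(p)=O(S(p))$ for all $\ell\in\Lambda$. All coordinates are then $O(S)$ at $p$. Define the \emph{weight} $w(\ell)=\lim\ell(p)/S(p)$, and split $\Lambda=\Lambda'\oplus\Lambda''$ with $\Lambda'=\ker w$ and $S\in\Lambda''$. Call $T_j$ \emph{long} if $w(T_j)>0$, and \emph{short} otherwise.

Let $\A'$ be the Dulac algebra given by $v$, the short $T_j$ and $\Lambda'$, with domains $D'_\eps$. Its complexity is lower. Its elements are bounded by $e^{o(S)}$ near $p$, so that
\[\qq=\{g\in\A':|g(p)|\le e^{-\theta S(p)}\text{ for some }\theta>0\}\]
is a prime ideal. Choose $c'_1,\dots,c'_r\in\qq$ with a minor $J'=\det\partial c'/\partial u\notin\qq$ and with $r$ maximal. Let $W$ be the regular variety they define.

The inverse function theorem gives a point $\bar p$ on $W$, with the same $z$-coordinates as $p$, such that $|p-\bar p|\le e^{-\theta S(p)}$ for some $\theta>0$. The ideal $\qq$ is unchanged if $p$ is replaced by $\bar p$. By maximality of $r$, it is stable under the derivations $\delta_j$ of $W$. Since $\rho(\bar p)=e^{-o(S)}$, statement (B) for $\A'$ shows that each element of $\qq$ vanishes on $W$ near $\bar p$. Statement (A) shows that $r<n$.

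By Lemma \ref{geometry}, one component $W_\eps$ of the complex manifold $W\cap D'_\eps$ contains almost all the $\bar p_i$. Thus \emph{every element of $\qq$ that is holomorphic on $D'_\eps$ vanishes on $W_\eps$.}

Fix a rational $\eta$ with $0<\eta<\theta$, and use coordinates $(\bar x,\nu)\in W\times\C^r$ given by
\[x=\bar x+(0,e^{-\eta S(\bar x)}\nu).\]
Then $p$ corresponds to $(\bar p,\nu(p))$, with $\nu(p)\to0$.

\medskip\noindent\textbf{The ring.}
Write $s=\Re S(\bar x)$. For $d\in\A'\setminus\qq$ divisible by $J'$, let $U=U(d,\eps)$ be the set of $\bar x\in W_\eps$ where
\[s>\eps^{-2},\quad|\Im S|<\eps s,\quad|\bar x|<s^2,\quad|d|>e^{-\eps s},\quad|\ell-w(\ell)S|<\eps s,\]
with $\ell$ running over a basis of $\Lambda$. It contains almost all the $\bar p_i$.

A \emph{coefficient} is a function $g/d^j$ on $U$, where $g\in\A'$ is holomorphic on $D'_\eps$. As $\eps$ decreases, a given coefficient is bounded by $e^{C\eps s}$, with $C$ independent of $\eps$. Either it vanishes identically, or $g\notin\qq$; in the second case it becomes invertible when we replace $d$ by $gd$ and decrease $\eps$.

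Let $\kappa>0$ and $t=e^{\kappa s}$. For $f=\sum f_\alpha\nu^\alpha$ put $|f|_t=\sum|f_\alpha|t^{|\alpha|}$. We consider functions $F(\bar x,\nu)$, holomorphic for $\bar x\in U$ and $|\nu_j|<t$, each given together with a formal series
\[\hat F=\sum_{\ell\in\Lambda'',\ w(\ell)\ge0}P_\ell\,e^{-\ell(\bar x)} .\]
Here the $P_\ell$ are polynomials in $\nu$ over the coefficients, and only finitely many terms lie below any given weight. Distinct terms have distinct weights. At each $\bar x\in U$ define
\begin{equation}\label{norm}
\|F\|=\sum_{w(\ell)<t}t^{w(\ell)}\,|P_\ell e^{-\ell}|_t\ +\ t^t\,\Big|F-\sum_{w(\ell)<t}P_\ell e^{-\ell}\Big|_t .
\end{equation}
If no $T_j$ is long, we require instead that $F$ be the sum of its series, and we let $\|F\|$ be the first sum in (\ref{norm}), extended over all $\ell$.

In both cases $\|FG\|\le\|F\|\,\|G\|$ and $|F|_t\le\|F\|$, and the norm does not increase when $\kappa$ decreases. Call $F$ \emph{admissible} if $\|F\|\le e^{Cs}$ on $U$, for some $d$, $\eps$, $\kappa$ and $C$. Let $\TT_m$ be the ring of germs along $p$ of the functions $e^{\ell(\bar x)}F$, where $\ell\in\Lambda''$ and $F$ is admissible and involves only $\nu_1,\dots,\nu_m$.

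\begin{lemma}\label{basic}
1) If $F$ is admissible and $\hat F$ has no term of weight zero, there is a $\theta>0$ such that $\|F\|\le e^{-\theta s}$ for all small $\kappa$ and $\eps$.

2) If $F$ is admissible and $P_\ell e^{-\ell}$ is the nonzero term of least weight in $\hat F$, then $e^\ell F$ is admissible.

3) $\TT_r$ is stable under differentiation, and contains $\A$.
\end{lemma}

\begin{proof}
1) Halving $\kappa$ multiplies the contribution of the terms of weight at least $M$, and that of the remainder, by at most $t^{-M/2}$. For large $M$ this outweighs $e^{Cs}$. Each of the finitely many other terms is at most $e^{(C'\eps+C'\kappa-w(\ell))s}$.

2) Halve $\kappa$. The new order of truncation $t^{1/2}$ satisfies $t^{1/2}+w(\ell)\le t$, so the new norm is at most $e^{Cs}$ times the old one.

3) Let $\eps'$ be much smaller than $\eps$. Around each point of $U(d,\eps')$, the set $U(d,\eps)$ contains a ball of radius $e^{-C\eps's}$ in the coordinates $z$. Cauchy's formula, after halving $\kappa$, gives stability under $\partial/\partial z_j$ and $\partial/\partial\nu_j$. The $\partial/\partial x_j$ are combinations of these over $\TT_r$, and conversely.

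The displacement $x-\bar x$ has small norm when $\kappa$ is small. Hence the coordinates and the exponentials lie in $\TT_r$. For a long $T_j=\ell'+\ell''$, write $e^{-mT_j}=e^{-m\ell'}e^{-m\ell''}$, where the first factor is a coefficient. By (\ref{dulac}), the Banach-valued function $\Phi_j(T_j(\bar x)+\zeta)$ has small norm (\ref{norm}), uniformly for $|\zeta|\le1$, once $\kappa$ is small. Expanding in $\zeta$, we get the same for $\Phi_j(T_j(x))$. Finally, expand (\ref{generator}) in powers of $x-\bar x$ and of the long $\Phi_j$. The Taylor coefficients are multilinear maps with geometric bounds, so the series converges in norm. Their values on fixed vectors are elements of $\A'$, all holomorphic on one $D'_\eps$.
\end{proof}

The next lemma is the only place where (C) is needed for (A) and (B).

\begin{lemma}[Quasi-analyticity]\label{flat}
If $F$ is admissible and $\hat F=0$, then $F$ is zero as a germ along $p$.
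\end{lemma}

\begin{proof}
This is clear if no $T_j$ is long. Otherwise, (\ref{norm}) gives
\begin{equation}\label{tiny}
|F|\le e^{Cs}t^{-t}\le\exp(-e^{\kappa s})
\end{equation}
for $\bar x\in U$ with $s$ large and $|\nu_j|<1$.

Add two coordinates $\sigma,\theta$, and add $\sigma$ to $\Lambda'$. The resulting algebra has fewer $T_j$ than $\A$, so Theorem \ref{ABC} holds for it. On the regular variety $\{c'=0,\ d^2=e^{-\sigma}\}$, let $M$ be the set of real points where $0<\theta<\eps$, where the short $T_j$ exceed $1/\theta$, and where
\[|v|<\theta,\quad S>\theta^{-2},\quad|\bar x|<\theta S^2,\quad|\sigma|<\theta S,\quad|\ell-w(\ell)S|<\theta S .\]
The point $\bar p$ lifts to $M$, with $\theta\to0$. Let $M_0$ be the component containing almost all of this lift. Its projection is a connected subset of $U$.

Lemma \ref{geometry} gives an arc of a regular curve, over $M_0$, along which $\theta\to0$. We parametrize its end by $S$, and write $\gamma(S)$ for the projection to $W$. Along this end $\sigma$ and all the elements of $\Lambda'$ are $o(S)$. So (C) applies, with $h=S$, to every sequence on the arc with $S\to\infty$.

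Fix $R>\pi/\kappa$. It follows that $\gamma$ extends holomorphically to the disc of radius $R$ about every sufficiently large real $S$, since a sequence of exceptions would contradict (C). These extensions patch together on a half-strip $|\Im S|<R$. The functions occurring in the definition of $U$ are asymptotically constant on the discs, or zero. Hence the image lies in $U(d,\eps')$, for any given $\eps'$, once $\Re S$ is large.

For $\omega\in\C^{n-r}$ with $|\omega|<1$, let $\gamma_\omega(S)$ be the nearby point of $W$ whose $z$-coordinate is that of $\gamma(S)$ plus $\omega e^{-S}$. It exists and lies in $U$, because $|J'|\ge e^{-o(s)}$ along $\gamma$. The function $F(\gamma_\omega(S),\nu)$ is holomorphic on a half-strip of half-width $R$, and satisfies (\ref{tiny}) there. Since $\kappa>\pi/2R$, the Phragm\'en--Lindel\"of principle shows that it is zero.

Varying $\omega$, we see that $F$ vanishes near a point of the projection of $M_0$. By connectedness it vanishes near almost all the $\bar p_i$.
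\end{proof}

\begin{lemma}[Division]\label{division}
The rings $\TT_m$ satisfy the hypotheses of Lemma \ref{ruckert}.
\end{lemma}

\begin{proof}
Let $F\neq0$. By Lemma \ref{flat} its series is nonzero. By Lemma \ref{basic} we may multiply by a unit and assume that $F=P+H$, where $P\neq0$ is a polynomial in $\nu$, and $H$ has positive weight and small norm. If $P$ has degree zero we can make it $1$, and the geometric series inverts $F$. In particular $\TT_0$ is a field.

Let $P$ have degree $e>0$. After a linear change, and division by a coefficient, it contains the monomial $\nu_m^e$. Modify the norm by using the radius $t^{1/2}$ for $\nu_1,\dots,\nu_{m-1}$ and the radius $t$ for $\nu_m$. Then $K=F-\nu_m^e$ has
\[\|K\|\le e^{C\eps s}t^{e-1/2}+\|H\|\le t^e/2\]
when $\eps$ is small compared with $\kappa$.

Let $\tau$ take the quotient upon division by $\nu_m^e$, in a function and in each term of its series. It has norm at most $t^{-e}$. For admissible $G$, the sum
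\[Q=\sum_{j\ge0}(-\tau K)^j\tau G\]
therefore converges in norm; here $\tau K$ is multiplication by $K$ followed by $\tau$. It is also a finite sum in each weight, since each factor $P-\nu_m^e$ lowers the degree in $\nu_m$ and each factor $H$ raises the weight. So $Q$ is admissible. As $\tau(G-QF)=0$, the remainder $G-QF$ is a polynomial in $\nu_m$ of degree less than $e$.

For $G=\nu_m^e$ the term of weight zero in $Q$ is $1$. So $Q$ is a unit, and $QF$ is a monic polynomial.
\end{proof}

Lemma \ref{ring} now applies to the localization of $\TT_r$ at the inverted coordinates. Since $r<n$, this proves (A) and (B). In particular Lemma \ref{geometry} is available for $\A$.

\medskip\noindent\textbf{Proof of (C).}
The ideal $\pp$ contains $n-1$ elements with independent differentials. Hence $r=n-1$, the variety $W$ is a curve, and $\TT_r/\pp$ is a finite field extension of $\TT_0$. Near $p$, the curve $Z$ is a graph over $W$, on which the elements of $\pp$ vanish.

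Apply (C) for $\A'$ to $W$, $\bar p$ and $S$. We get unit discs in $W$, with parameter $\zeta=S-S(\bar p)$, on which the nonzero coefficients are asymptotically constant. For each $U$, almost all of them lie in $U$. For $\ell\in\Lambda''$ the derivative $d\ell/dS$ along $W$ is bounded at $\bar p$, by l'H\^opital's rule. It is a quotient of elements of $\A'$, so it is bounded on the discs.

Take any radii $r_i\to0$ with $r_i\ge1/S(p_i)$. A nonzero element of $\TT_0$ has the form $P e^{-\ell}(1+H)$, with $P$ a coefficient and $H$ small. It is therefore asymptotically constant on $|\zeta|<r_i$.

Now let $g\in\TT_r/\pp$ be nonzero, with minimal polynomial $\sum a_jY^j$ over $\TT_0$. The leading coefficient and the discriminant do not vanish on these discs, so the root $g$ extends holomorphically over them. The ratio $Y=g/g(p)$ equals $1$ at the centre, and solves
\[\sum_j a_j(p)g(p)^j(1+o(1))\,Y^j=0 .\]
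After division by its largest coefficient, this equation tends to a nonzero polynomial equation independent of $\zeta$. By continuity $Y\to1$ uniformly.

Applying this to the $\nu_j$, we lift the discs to $Z$. All elements of $\A$ that are nonzero at $p$ are asymptotically constant on the lifts. Since $S(x)-S(\bar x)$ is exponentially small, $dS(x)/d\zeta\to1$ on the discs of half the radius. The derivative $h'=dh/dS$ along $Z$ is asymptotically constant, and $h'(p)\to\infty$ by l'H\^opital's rule. Choose the $r_i$ so that $r_i|h'(p_i)|\to\infty$. Then $h$ is injective on the smaller discs, and its image contains the disc of radius $R$ about $h(p_i)$. This proves (C), and ends the induction.

\section{From necks to Dulac germs.}\label{sec:neck}

Let $L$ be a self-adjoint operator on a Hilbert space $H_0$, with spectrum in $\Z\setminus\{0\}$. Let $H_\sigma$ be the domain of $|L|^\sigma$, with norm $|\cdot|_\sigma$, and let $\Pi_\pm$ be the positive and negative spectral projections. Consider the equation
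\begin{equation}\label{flow}
\dot U=LU+\NN(q,U)\,U .
\end{equation}
Here $\NN$ is a bounded holomorphic map from a neighbourhood of $0$ in $\C^a\times H_{1/2}$ to the bounded operators $H_1\to H_0$, and $\NN(q,0)=0$. Following Shilnikov \cite{Sh}, we prescribe $\xi=\Pi_-U(0)$ and $\eta=\Pi_+U(T)$.

\begin{theorem}\label{neck}
There is a $\delta>0$ with the following properties. For $|q|$, $|\xi|_{1/2}$, $|\eta|_{1/2}<\delta$ and real $T>2$, this problem has a small solution in $C^0(H_{1/2})\cap L^2(H_1)$, depending continuously on the data and on $T$. Every solution with $\sup|U|_1<\delta$ arises in this way. The map $\Sh_T(q,\xi,\eta)=(U(0),U(T))$ has the form
\[\Sh_T=\Sh_\infty+\Phi(T),\]
where $\Phi$ is a Dulac germ with values in the Banach space of bounded holomorphic maps of $(q,\xi,\eta)$.
\end{theorem}

\begin{proof}
\emph{Complex lengths.} Let $\Omega=\{\Re T>2,\ |\Im T|<e^{\Re T/4}\}$. For $T\in\Omega$, join $0$ to $T$ by a path $\gamma(\tau)$ with $\Re\gamma(\tau)=\tau$. We take it horizontal except over the unit interval centred at $\Re T/2$, where it is affine. Put
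\[\omega(\tau)=e^{-\frac12\min(\tau,\Re T-\tau)},\qquad \|U\|=\sup|U/\omega|_{1/2}+\|U/\omega\|_{L^2(H_1)} .\]
Consider $dU/d\tau=\gamma'LU+f$. Pair $\Pi_\pm U/\omega$ with the equation in $H_{1/2}$, and integrate from the end at which it is prescribed. The imaginary part of $\gamma'$ drops out, and $|\omega'/\omega|\le1/2$. We get
\[\|U\|\le C\bigl(|\xi|_{1/2}+|\eta|_{1/2}+\|f/\omega\|_{L^2(H_0)}\bigr),\]
with $C$ independent of $T$. On $\Omega$ the product $|\gamma'|\omega$ is bounded. So $f=\gamma'\NN(q,U)U$ satisfies $\|f/\omega\|_{L^2(H_0)}\le C\|U\|^2$, together with the corresponding Lipschitz bound.

The contraction principle gives a solution, holomorphic in $(q,\xi,\eta)$ and bounded uniformly for $T\in\Omega$. For real $T$, the same estimate without the weight, applied to a difference of two solutions, gives the uniqueness statement. Continuity in $T$ follows by rescaling the interval.

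\emph{Monodromy.} Let $\Sh^n_T$ be the part of $\Sh_T$ that is homogeneous of degree $n$ in $(\xi,\eta)$. By decreasing $\delta$ we can arrange that $\|\Sh^n_T\|\le\beta^n$ on $\Omega$, with $\beta$ as small as we wish. We claim that $\Sh^n_T$ is holomorphic in $T$, and that $\Sh^n_{T+2\pi\mathrm ij}$ is a polynomial of degree less than $n$ in the integer $j$, as long as the argument stays in $\Omega$.

First cut down (\ref{flow}) by a spectral projection of $L$ onto a bounded interval. The homogeneous parts of the solution are then found recursively, by integrating exponential polynomials. The part of degree $n$ is a finite sum of terms $t^aT^be^{mt+m'T}$, with $m,m'\in\Z$ and $a+b<n$, whatever the path. So the claim holds in this case. As the interval grows, the uniform contractions converge pointwise, and so do their fixed points. The claim passes to the bounded limit.

\emph{The expansion.} By the claim, for small $\lambda\ne0$ there is a polynomial $Q_n(\lambda,\cdot)$ of degree less than $n$, holomorphic in $\lambda$, such that $Q_n(e^{-T},T)=\Sh^n_T$. Let $J$ be at least a large constant times $n$, and let $|\lambda|=(10J)^{-4}$. Write $\lambda=e^{-T}$ with $|\Im T|\le\pi$. The $n$ nodes
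\[T+2\pi\mathrm i\,j\lfloor J/n\rfloor,\qquad0\le j<n,\]
lie in $\Omega$. Lagrange's interpolation formula gives $\|Q_n(\lambda,\tau)\|\le(C\beta)^n$ for $|\tau|\le J$, with an absolute constant $C$. We take $C\beta\le1/2$. Then $Q_n(\cdot,\tau)$ extends over $\lambda=0$, and is bounded by $2^{-n}$ on the disc $|\lambda|\le1/K$, where $K=(C(n+|\tau|))^4$.

Its Taylor coefficients therefore satisfy $\|P_{n,m}(\tau)\|\le2^{-n}K^m$. Taking $\tau=T$ and $\lambda=e^{-T}$, we have for $N\geq1$
\[\Big\|\Sh^n_T-\sum_{0\le m<N}P_{n,m}(T)\lambda^m\Big\|\le2^{-n}(4K|\lambda|)^N .\]
This is Taylor's estimate if $K|\lambda|\le1/2$, and the triangle inequality otherwise.

Now sum over $n$. The entire function $P_m=\sum_nP_{n,m}$ is $O(|\tau|^{4m})$, so it is a polynomial, and $P_0$ is a constant $\Sh_\infty$. The total error is at most $(C(N+|T|))^{4N}e^{-N\Re T}$. For $N\le e^{\Re T/10}$, and $T$ large in a sector, this is at most $e^{-N\Re T/2}$. This is (\ref{dulac}).
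\end{proof}

We now put the Yang--Mills equations in the form (\ref{flow}). Take geodesic polar coordinates about $q\in X$, using a local analytic orthonormal frame, and let the radius $r$ satisfy $\dot r=-r$. The metric is conformal to $dt^2+h(q,r)$. Here $h(q,r)$ is a metric on $S^3$ that depends analytically on $(q,r)$ and is round for $r=0$. Below, $*$, $d^*$, $\Delta$ and mean values refer to the round metric.

Write a connection as $a(t)+\phi\,dt$. Its electric field is $\mathcal E=\dot a-d_a\phi$, and we put $e=**_h\mathcal E$. The Yang--Mills equations read
\begin{equation}\label{ym}
d_a^*e=0,\qquad\dot e+[\phi,e]=*\,d_a*_hF_a .
\end{equation}
If the curvature and its derivatives are small, Uhlenbeck's theorem \cite{U1} on each slice gives a gauge in which $a$ is small and $d^*a=0$. This gauge is unique up to a constant on each slice. Solving an ordinary differential equation for these constants, we make the mean of $\phi$ vanish. We call this the \emph{slice gauge}.

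Let $\mathbf P$ be the projection onto coclosed $1$-forms, and write $e=\pi+d\psi$ with $\pi=\mathbf Pe$ and $\psi$ of mean zero. Put
\[U=(r,a,\pi)\in H_{1/2}=\R\oplus H^{7/2}\oplus H^{5/2},\]
where the last two factors are Sobolev spaces of coclosed forms. The conditions
\[d_a^*(\pi+d\psi)\text{ is constant on }S^3,\qquad d^*(*_h*e+d_a\phi)=0\]
determine $\psi\in H^{9/2}$ and $\phi\in H^{7/2}$ as holomorphic functions of $q$ and of small $U$. What remains is the system
\begin{equation}\label{reduced}
\dot r=-r,\qquad\dot a=\mathbf P(*_h*e+[a,\phi]),\qquad\dot\pi=\mathbf P(*\,d_a*_hF_a-[\phi,e]).
\end{equation}

\begin{lemma}\label{reduction}
The system (\ref{reduced}) has the form (\ref{flow}). A small solution of it solves (\ref{ym}), provided that $d_a^*e=0$ at $t=0$.
\end{lemma}

\begin{proof}
The linear part is $L(r,a,\pi)=(-r,\pi,\Delta a)$. On coclosed $1$-forms of $S^3$ the eigenvalues of $\Delta$ are $2^2,3^2,\dots$. So, for Sobolev norms defined by $\Delta$, the operator $L$ is self-adjoint with spectrum $\{-1,\pm2,\pm3,\dots\}$. The other terms linear in $(a,\pi)$ are operators $H_1\to H_0$ that vanish at $r=0$. By Sobolev multiplication, the remaining terms are holomorphic maps $H_{1/2}\to H_{1/2}$ that vanish to second order. This proves the first claim.

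Given a solution, $c(t)=d_a^*e$ is constant on each slice. The difference between the two sides of the second equation in (\ref{ym}) is an exact form $df$. Since $[\mathcal E\wedge*_h\mathcal E]=0$ and $[F_a\wedge*_hF_a]=0$, we have
\[d_a^*df=\dot c+[\phi,c].\]
Integrate over $S^3$, using $d^*a=0$ and $\int\phi=0$. This gives $\dot c=0$, so $c=0$. Then $d_a^*df=0$, and $df=0$ because $a$ is small.
\end{proof}

Since $X$ is compact, the constant $\delta$ of Theorem \ref{neck} and the bounds on $\Sh_T$ can be taken independent of the centre.

\section{From connections to Dulac algebras, and back again.}\label{sec:glue}

Let $A_i$ be a sequence of Yang--Mills connections of energy at most $E$. We fix a small $\eps>0$ and pass to subsequences freely. We use the usual decomposition into a bubble tree (compare \cite{Pa,Fe1}), in the following form. There are finitely many disjoint geodesic annuli, the \emph{necks},
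\[\varrho_e\le\operatorname{dist}(x,q_e)\le r_e,\qquad T_e=\log(r_e/\varrho_e)\to\infty ,\]
where we omit the index $i$. The components of their complement are the \emph{bodies}. These have the following properties.
\begin{itemize}
\item On each neck, prolonged by two units of $t$ at both ends, the radius is at most $\eps$. The curvature and its first ten derivatives, measured in the cylindrical metric, are also at most $\eps$.
\item The main body is $X$ minus disjoint balls of fixed radii, whose centres converge.
\item The body inside the neck $e$ is the ball $B(q_e,\varrho_e)$ minus balls $B(q_f,r_f)$. Here $r_f/\varrho_e$ is fixed, and $q_f=\exp_{q_e}(\varrho_ey_f)$ with $y_f$ convergent. After rescaling by $\varrho_e$, the limiting holes are disjoint and lie in the interior of the unit ball.
\item On the rescaled bodies the curvature and its derivatives are bounded.
\end{itemize}

We recall why. By Vitali's lemma and Uhlenbeck's estimate for small energy \cite{U2}, there is a bounded number of balls $B(x_j,s_j)$ such that
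\[|F(x)|\le C+C\max_j(\operatorname{dist}(x,x_j)+s_j)^{-2}.\]
About each $x_j$, only a bounded number of dyadic annuli carry more than a given small energy. Consider their radii, the $s_j$, the distances between the $x_j$, and the number $1$. Arrange that all ratios of these numbers converge in $[0,\infty]$. The necks are the annuli about clusters of the $x_j$ that lie between consecutive inequivalent scales. Neither an energy identity nor a decay estimate on the necks is needed.

\medskip\noindent\textbf{Parameters.}
Let $\vartheta$ consist of the centres of the holes of the main body, the vectors $y_f$, and the radii $\varrho_e$. Then $\vartheta_i$ converges to a value $\vartheta_0$ at which all the $\varrho_e$ vanish. The centres $q_e$ and radii $r_e$ are analytic functions of $\vartheta$.

The rescaled metric $\varrho^{-2}\exp_q(\varrho\,\cdot)^*g$ is analytic in $(q,\varrho)$ and in the space variable, including at $\varrho=0$. So are the rescaled polar coordinates about the holes. Using fixed cut-off functions, we identify the disjoint union of the bodies with one compact manifold with boundary $Y$, in such a way that its collars carry these polar coordinates. The Hodge star $*_\vartheta$ on $2$-forms of $Y$ then depends holomorphically on $\vartheta$, in every $C^m$ norm. We also fix a metric on $Y$ that is the round product metric on the collars.

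\medskip\noindent\textbf{Gauges.}
Put $A_i$ in slice gauge on each prolonged neck. By Uhlenbeck's compactness theorem \cite{U1}, the restrictions to $Y$ can be regarded as connections on one bundle, converging smoothly to a connection $B_0$. The slice trivializations of the collars then converge too, along a subsequence. After gauge transformations tending to the identity, they are independent of $i$.

Next, the Dirichlet problem for $d_{B_0}^*d_{B_0}$ is invertible. So further small gauge transformations, equal to the identity on $\partial Y$, give $A_i|_Y=B_0+b_i$ with $b_i\to0$ in the space
\[\mathcal X=\{b\in H^4(Y):d_{B_0}^*b=0,\ \text{the restriction of $b$ to $\partial Y$ is coclosed}\}.\]
If there are no necks, the usual slice theorem gives the same conclusion.

\medskip\noindent\textbf{Equations.}
A connection $B=B_0+b$ has Cauchy data $(r,B|_{S^3},\mathbf Pe)\in H_{1/2}$ on each boundary sphere, where $r$ is given by $\vartheta$. Call them $C_e^0$ at the outer end of the neck $e$, and $C_e^1$ at its inner end. Let $\Sh_{e,\infty}+\Phi_e(T)$ be the map of Theorem \ref{neck} for this neck, and let $\varphi_e$ be a variable in the Banach space where $\Phi_e$ takes its values. Define
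\[\KK(b,\vartheta,\varphi)=\Bigl(d_B*_\vartheta F_B,\ \bigl((C_e^0,C_e^1)-(\Sh_{e,\infty}+\varphi_e)(q_e,\Pi_-C_e^0,\Pi_+C_e^1)\bigr)_e\Bigr).\]
For small $\eps$, this map is holomorphic near $(0,\vartheta_0,0)$, with values in $H^2(Y)\oplus\bigoplus_eH_{1/2}^2$. By the uniqueness in Theorem \ref{neck}, it vanishes at $(b_i,\vartheta_i,(\Phi_e(T_{e,i}))_e)$. These points tend to $(0,\vartheta_0,0)$.

\begin{lemma}\label{fredholm}
For small $\eps$, the derivative $\KK'$ of $\KK$ with respect to $b$ at $(0,\vartheta_0,0)$ has finite dimensional kernel and closed range.
\end{lemma}

\begin{proof}
Put $\Theta=\|\KK'b\|+\|b\|_{H^3}$. It suffices to prove that $\|b\|_{H^4}\le C\Theta$. Away from $\partial Y$ this is the interior estimate, since the linearized Yang--Mills operator together with $d_{B_0}^*$ has injective symbol.

Cut off $b$ to a form $b'$ supported in the collars. Let $\alpha$ be its tangential boundary value. Let $\tilde\alpha$ be a cut-off of $e^{-\tau\sqrt\Delta}\alpha$, where $\tau$ is the distance to the boundary. For the product metric, $e^{-\tau\sqrt\Delta}\alpha$ is killed by $d^*$ and by $d^*d$. The form $b'-\tilde\alpha$ has zero tangential part on $\partial Y$. On the collars our operators differ from $d^*$ and $d^*d$ by $O(\eps)$. The elliptic estimate for the Hodge Laplacian with relative boundary conditions gives
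\begin{equation}\label{collar}
\|b'-\tilde\alpha\|_{H^4}\le C_0\eps\|b'\|_{H^4}+C\Theta ,
\end{equation}
where $C_0$ denotes constants independent of $\eps$.

Taking traces, we find that the linearized Cauchy data are $(0,\alpha,\sqrt\Delta\,\alpha)$ at an outer end and $(0,\alpha,-\sqrt\Delta\,\alpha)$ at an inner end, up to errors bounded as in (\ref{collar}). The first vector is killed by $\Pi_-$ and the second by $\Pi_+$. So neither contributes to the arguments of $\Sh_{e,\infty}$, and the neck components of $\KK'b$ equal these vectors up to the same errors. Hence $\|\alpha\|_{H^{7/2}}$, and with it $\|\tilde\alpha\|_{H^4}$, is also bounded as in (\ref{collar}). For small $\eps$ the term $C_0\eps\|b'\|_{H^4}$ is absorbed.
\end{proof}

Project the equation $\KK=0$ onto the range of $\KK'$, and apply the implicit function theorem. Every solution near $(0,\vartheta_0,0)$ has the form $b=\beta(v,\varphi)$, where $\beta$ is holomorphic, and $v$ consists of $\vartheta-\vartheta_0$ and the component of $b$ in $\ker\KK'$.

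Consider the Dulac algebra with coordinates $(v,(T_e)_e)$ and with $\Lambda$ spanned by the $T_e$. Write $\Phi(T)=(\Phi_e(T_e))_e$. For each real continuous linear functional $\lambda$, the function
\[f_\lambda(v,T)=\lambda\Bigl(\KK\bigl(\beta(v,\Phi(T)),\vartheta,\Phi(T)\bigr)\Bigr)\]
is of the form (\ref{generator}). These functions have a common domain, and they vanish at the parameters $p_i$ of the connections $A_i$. By Theorem \ref{finite}, infinitely many of the $p_i$ lie on a connected real-analytic manifold $M$ on which all the $f_\lambda$ vanish.

\medskip\noindent\textbf{Back to connections.}
A point of $M$ gives a Yang--Mills connection $B$ on $Y$, and a solution of (\ref{reduced}) on each neck with the same Cauchy data. The component $r$ of the matching condition says that $\varrho_e=r_ee^{-T_e}$. So the bodies and necks with these parameters fit together to form $X$, with its given conformal structure.

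The connection $B$ satisfies $d_a^*e=0$ on $\partial Y$. Its whole electric field there is therefore the one determined by $(a,\pi)$, and by Lemma \ref{reduction} the neck solutions are Yang--Mills. The tangential connections and the electric fields agree across each interface. In a temporal gauge near the interfaces, the glued connection is thus a weak solution, of class $W^{1,p}$ for every finite $p$. By Uhlenbeck's regularity theorem \cite{U1,U2} it is gauge equivalent to a smooth one. At $p_i$ we recover $A_i$.

The pieces depend continuously on the point of $M$, and their curvatures are locally uniformly bounded. By Uhlenbeck's compactness theorem, the gauge equivalence class of the glued connection is a continuous function on $M$, for the $C^\infty$ topology.

Finally, every Yang--Mills connection on $X$ has a neighbourhood in which all Yang--Mills connections have the same energy. This is the consequence of the \L ojasiewicz--Simon inequality \cite{FM} recalled in the introduction. So the energy is constant on $M$, and we have proved the following sharper form of our result.

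\begin{theorem}
Let $X$ be a closed real-analytic Riemannian four-manifold and $G$ a compact Lie group. Every sequence of Yang--Mills $G$-connections on $X$ with bounded energy, whether or not it bubbles, has a subsequence lying, up to gauge, in a continuous family of Yang--Mills connections parametrized by a connected real-analytic manifold. The energy is constant on this family.
\end{theorem}

Applied to a sequence chosen from distinct path components, or with distinct energies, this gives Theorem \ref{main}.

\end{document}
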